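\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}

\title{$L^p$-improving estimates for averages on arbitrary smooth submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
D. Oberlin observed that convolution with a measure $\mu$ can map $L^p$ to $L^q$ only if $\mu(K) \leq C |K|^{1/p-1/q}$ for every ellipsoid $K$. Here the converse is proved, on the line of duality and up to the endpoint, for smooth submanifolds of every dimension and codimension, with no hypothesis on the way in which curvature degenerates. Oberlin's condition therefore determines the optimal $L^p$-improving gain. More generally, throughout the range $p \leq 2 \leq q$, the type set is determined up to its boundary by testing the operator and its adjoint on ellipsoids.
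\end{abstract}

This paper determines how much integrability is gained by averaging over the translates of a smooth submanifold. Let $U \subset \R^d$ be open, let $\gamma : U \rightarrow \R^N$ be any $C^\infty$ map, and let $\mu(A) := |\gamma^{-1}(A)|$, where $|\cdot|$ is Lebesgue measure. For a bounded function $\psi$ with compact support in $U$, set
\[ Tf(x) := \int f(x - \gamma(t)) \psi(t) \, dt. \]
If $K$ is an ellipsoid, then $\mu * \chi_{K-K} \geq \mu(K)$ on $K$. Hence, as Oberlin \cite{oberlin2000}, \cite{oberlin2003} pointed out, convolution with $\mu$ can be bounded from $L^p$ to $L^q$ only if
\begin{equation} \mu(K) \leq C |K|^\alpha \quad \mbox{for all ellipsoids } K \subset \R^N \label{oberlin} \end{equation}
with $\alpha = \frac{1}{p} - \frac{1}{q}$. The main result is that nothing else limits the gain:
\begin{theorem} \label{main}
If \eqref{oberlin} holds for some $\alpha > 0$, then $T$ is bounded from $L^p(\R^N)$ to $L^{p'}(\R^N)$ whenever $0 \leq \frac{1}{p} - \frac{1}{p'} < \alpha$.
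\end{theorem}
A partition of unity gives the following consequence.
\begin{corollary}
Let $\mu$ be surface measure on a smooth closed submanifold of $\R^N$ of any dimension. The supremum of $\frac{1}{p} - \frac{1}{q}$ over all pairs with $\mu * L^p \subset L^q$ equals the supremum of the exponents $\alpha$ for which \eqref{oberlin} holds.
\end{corollary}
Theorem \ref{main} also converts Fourier restriction theorems into convolution estimates, since an inequality $\|\hat f\|_{L^2(\mu)} \leq C \|f\|_r$ implies \eqref{oberlin} with $\alpha = 2/r'$ by Knapp's example.

Away from the line of duality, \eqref{oberlin} is not sufficient, even for the sphere. It remains true, however, that only ellipsoids need to be used as inputs:
\begin{theorem} \label{testing}
Suppose $1 \leq p_0 \leq 2 \leq q_0 \leq \infty$, $p_0 \neq q_0$, and $\frac{1}{p_0} + \frac{1}{q_0} \geq 1$. If
\begin{equation} \| \mu * \chi_K \|_{q_0} \leq C |K|^{1/p_0} \quad \mbox{for all ellipsoids } K \subset \R^N, \label{ellipsoids} \end{equation}
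then $T$ is bounded from $L^p$ to $L^q$ for every $(\frac{1}{p},\frac{1}{q})$ on the open segment joining $(\frac{1}{p_0},\frac{1}{q_0})$ to $(\frac{1}{2},\frac{1}{2})$.
\end{theorem}
The exponents with $\frac{1}{p} + \frac{1}{q} \leq 1$ are reached by duality, so theorem \ref{testing} identifies the type set of a closed submanifold, up to its boundary, in the whole square $p \leq 2 \leq q$. No claim is made about endpoints, or about sharpness outside this square.

The proof has two parts. The first section shows that nearly extremal sets may be replaced by polynomial images of a cube. The starting point is the principle of Gressman \cite{gressman2009} that, as far as polynomials can tell, an arbitrary subset of the line has a large piece which behaves like an interval. In higher dimensions the interval becomes a curved cell, whose projections may be far larger than those of the original set; extremality and a symplectic argument show that this costs nothing. The second section straightens the cell. It is regarded as an algebraic variety in a space of truncated power series and is translated to infinity there, whereupon its fibers become translates of a single box.

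For curves, the type set was found up to its boundary by Tao and Wright \cite{tw2003}, building on Christ \cite{christ1998}; endpoint estimates in the polynomial case are due to Gressman \cite{gressman2009} and to Christ, Dendrinos, Stovall, and Street \cite{cdss2020}. For hypersurfaces there are sharp results under nonvanishing curvature \cite{littman1973}, for convex surfaces of finite type \cite{iss1999}, and for several classes of surfaces in $\R^3$ \cite{dz2017}, \cite{schwend2020}, \cite{greenblatt2021}. Oberlin \cite{oberlin2000} proved a restricted weak-type converse of \eqref{oberlin} for hypersurfaces at the largest exponent $\alpha = \frac{N-1}{N+1}$ under a multiplicity hypothesis; see also \cite{gressman2013}. In intermediate dimensions, Gressman identified the largest possible $\alpha$ and the corresponding affine measure \cite{gressman2019}, characterized boundedness on one scaling line by a testing condition \cite{gressman2022}, and treated the maximally nondegenerate operators \cite{gressman2023}. Fraser \cite{fraser2026} gives a recent account of \eqref{oberlin} as a necessary condition.

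That near-extremals should be semialgebraic was suggested by Christ \cite{christ2011}. Several tools below are borrowed as well: the use of mass transport follows Barthe \cite{barthe1998}, polynomial partitioning is due to Guth and Katz \cite{gk2015}, the notion of genericity is modeled on Hrushovski's coarse dimension \cite{hrushovski2013}, and the interpretation of orders of Jacobians as codimensions in jet spaces comes from algebraic geometry (see \cite{elm2004}).

\section{Replacement of sets by polynomial images}

Write $Q^n := [-1,1]^n$. For a polynomial map $f : Q^n \rightarrow \R^r$, let $J(f)$ be the maximum over $Q^n$ of the absolute values of the $r \times r$ minors of $df$. Throughout the paper,
\begin{equation} \tfrac{1}{2} \leq c_2 \leq c_1 < 1, \qquad c_1 + c_2 > 1. \label{exponents} \end{equation}
Given maps $\pi_1,\pi_2 : \R^n \rightarrow \R^N$ and Borel sets $E_1,E_2$ of positive, finite measure, let
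\[ \Lambda(E_1,E_2) := |Q^n \cap \pi_1^{-1} E_1 \cap \pi_2^{-1} E_2|, \qquad \rho(E_1,E_2) := \frac{\Lambda(E_1,E_2)}{|E_1|^{c_1} |E_2|^{c_2}}. \]
In this section $\delta$ runs through a sequence tending to zero, and all sets and maps may depend on $\delta$. Dimensions, implied constants, and the positive numbers $C, \kappa, \eta, \epsilon$ do not.

\begin{theorem} \label{cells}
Let $\pi_1,\pi_2$ be polynomial maps with bounded degrees and coefficients which push Lebesgue measure on $Q^n$ forward to measures with bounded densities. Suppose that $\Lambda(E_1,E_2) \geq \delta^C$ and that
\begin{equation} \rho(E_1',E_2') \leq 2 \rho(E_1,E_2) \quad \mbox{whenever } E_1' \subset E_1, \ E_2' \subset E_2. \label{extremal} \end{equation}
Then for every $\epsilon > 0$ there are, along a subsequence, polynomial maps $z : Q^n \rightarrow \frac{3}{2} Q^n$ of bounded degree such that $J(z) \geq \delta^{C+1}$ and
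\[ \rho(E_1,E_2) \leq \delta^{-\epsilon} \frac{J(z)}{J(\pi_1 \circ z)^{c_1} J(\pi_2 \circ z)^{c_2}}. \]
\end{theorem}

A semialgebraic set has complexity at most $D$ if it is described by at most $D$ polynomials of degree at most $D$. The complexity of a map is that of its graph. In fixed dimensions the following facts are standard.
\begin{enumerate}
\item[(S1)] A fixed first-order construction (projection, closure, differentiation, choice of a section) raises complexity at most polynomially. Cylindrical decompositions have polynomially many cells, of polynomial complexity \cite{bpr2006}.
\item[(S2)] In a fixed ball, the $h$-neighborhood of the zero set of a nonzero polynomial of degree $D$ has measure $O(Dh)$ \cite{wongkew1993}.
\item[(S3)] If $f$ is a $C^1$ map of complexity $D$ from a subset of a fixed ball to $\R^r$, its image has measure at most $O(D^{O(1)})$ times the supremum of the $r \times r$ minors of $df$. (Apply the area formula on a section, whose $r$-dimensional measure is bounded by Crofton's formula.)
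\end{enumerate}

\subsection{Refinements and generic coordinates}

Consider a probability space and an event $\Omega$ of probability at least $\delta^{o(1)}$. To \emph{refine} is to pass to a subsequence and replace $\Omega$ by a subset which again has probability at least $\delta^{o(1)}$. Random variables are always restricted to the current $\Omega$, and estimates for them are uniform on it. Countably many successive refinements can be combined into one: choose the $m$-th term from the $m$-th refinement, so far out that the first $m$ quantities denoted $o(1)$ are below $1/m$. In particular, by pigeonholing, any countable family of random variables $g$ may be assumed to have \emph{orders}, meaning that $\log|g|/\log \delta$ converges uniformly to a constant in $[-\infty,\infty]$. Further refinement does not change an order.

Call a set or map \emph{tame} if it is semialgebraic of complexity at most $\delta^{-o(1)}$. Call a set \emph{small} if it is tame and has measure at most $\delta^\kappa$ for some $\kappa > 0$. A bounded random vector $\sigma$ in $\R^r$ is \emph{generic} if no refinement places it inside a small set. Genericity also survives refinement.

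\begin{proposition} \label{generic}
Let $\sigma$ be a bounded random vector in $\R^r$.
\begin{enumerate}
\item[(a)] If $\sigma$ is not generic, then after refinement $\sigma_i = g(\sigma_1,\ldots,\sigma_{i-1}) + O(\delta^\kappa)$ for some $i$, some tame $g$, and some $\kappa > 0$.
\end{enumerate}
Suppose instead that $\sigma$ is generic.
\begin{enumerate}
\item[(b)] For every $\kappa > 0$ there is an $\eta > 0$ such that, for small $\delta$, every set $S$ of complexity at most $\delta^{-\eta}$ and measure at most $\delta^\kappa$ satisfies ${\mathbb P}(\Omega \cap \{\sigma \in S\}) \leq \delta^\eta$.
\item[(c)] If $\sigma$ lies in a tame set $S$, then after refinement it lies in the middle half of a ball $B \subset S$ of radius $\delta^{o(1)}$.
\item[(d)] If $g$ is tame and $g(\sigma)$ has order at least $a$, then after refinement each fixed derivative of $g$ is bounded by $\delta^{a-o(1)}$ throughout such a ball.
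\end{enumerate}
\end{proposition}
\begin{proof}
For (a), refine so that $\sigma$ lies in a small set $S_r$. Given $S_i \subset \R^i$ of measure at most $\delta^{2\kappa_i}$, let $S_{i-1} \subset \R^{i-1}$ consist of the points over which the fiber of $S_i$ contains an interval of length $\delta^{\kappa_i}$. Then $S_{i-1}$ is small, and $S_0$ is empty. After refinement there is an $i$ with $(\sigma_1,\ldots,\sigma_i) \in S_i$ and $(\sigma_1,\ldots,\sigma_{i-1}) \notin S_{i-1}$. Thus $\sigma_i$ is within $\delta^{\kappa_i}$ of a boundary point of its fiber. By (S1) these boundary points are given by $\delta^{-o(1)}$ tame functions, and one more refinement selects one of them.

If (b) failed for every $\eta$, a diagonal sequence would contradict genericity. For (c), the $\delta^\epsilon$-neighborhood of $\partial S$ is small, within any fixed ball, by (S2). By (b), at least half of $\Omega$ avoids it, and this remains so if $\epsilon$ is allowed to tend to zero slowly. Now pigeonhole among cubes of side a small multiple of $\delta^\epsilon$.

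For (d), the points near which $g$ is not $C^m$ form a tame null set, which may be discarded by (b). If $\partial_i g(\sigma)$ had order less than $a$, part (c) would give a ball of radius $\delta^{o(1)}$ on which $g$ is $C^1$, $|g| \leq \delta^{a-o(1)}$, and $|\partial_i g| \geq \delta^{a-\kappa}$. This contradicts the mean value theorem. By induction every derivative has order at least $a$ at $\sigma$. Apply (c) to the first $m$ of these bounds and diagonalize.
\end{proof}

The next proposition takes the place of the interval in \cite{gressman2009}.
\begin{proposition} \label{coordinates}
Let $X$ be a bounded random vector in $\R^r$ with density $O(\delta^{-C})$. After refinement, $X = Z(\sigma)$, where $\sigma$ is generic in $\R^r$, the map $Z$ is tame and injective, and $\det dZ(\sigma)$ has an order in $[0,C]$.
\end{proposition}
\begin{proof}
Consider the numbers $b$ for which, after some refinement, there is an injective tame map $P$, of class $C^1$ near $X(\Omega)$, with $P(X) \in Q^r$ and $|\det dP(X)| \geq \delta^{-b+o(1)}$. The value $b=0$ is allowed. A change of variables gives ${\mathbb P}(\Omega) \leq \delta^{b-C-o(1)}$, so $b \leq C$. By diagonalization the supremum is attained; let $\sigma := P(X)$ for a corresponding $P$. If $\sigma$ were not generic, proposition \ref{generic}(a) would allow $\sigma_i$ to be replaced by $\delta^{-\kappa/2}(\sigma_i - g(\sigma_1,\ldots,\sigma_{i-1}))$. Since $\sigma$ has a density, the points where $g$ is not $C^1$ can be ignored, and $b$ would increase by $\kappa/2$. So $\sigma$ is generic. Take $Z := P^{-1}$; by maximality, $\det dZ(\sigma)$ has order $b$ after refinement.
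\end{proof}

\subsection{A rank inequality for extremal sets}

Assume the hypotheses of theorem \ref{cells}, and let $w$ be uniformly distributed on $W := Q^n \cap \pi_1^{-1} E_1 \cap \pi_2^{-1} E_2$. Condition \eqref{extremal} reads
\begin{equation} {\mathbb P}(\pi_1 w \in E_1', \ \pi_2 w \in E_2') \leq 2 \left( \frac{|E_1'|}{|E_1|} \right)^{c_1} \left( \frac{|E_2'|}{|E_2|} \right)^{c_2}. \label{hyper} \end{equation}
Three applications of proposition \ref{coordinates} give generic vectors $s,s_1,s_2$ with
\[ w = Z(s), \qquad \pi_j w = Z_j(s_j). \]
Let $b$ and $b_j$ be the orders of $\det dZ(s)$ and $\det dZ_j(s_j)$. The tame maps $\varpi_j := Z_j^{-1} \circ \pi_j \circ Z$ send $s$ to $s_j$. By proposition \ref{generic}(d), their derivatives may be assumed to be at most $\delta^{-o(1)}$ on a ball containing $s(\Omega)$. Some $N \times N$ minor of $d \varpi_j(s)$ has order zero. Otherwise all these minors would be $O(\delta^\kappa)$ on such a ball, whose image would be small by (S3), although it contains the generic vector $s_j$.

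In any ring of random variables which all have nonnegative orders, the elements of positive order form a prime ideal. Linear independence and rank will refer to the fraction field of the quotient. Thus a family of vectors is independent exactly when one of its maximal minors has order zero.

\begin{proposition} \label{rankprop}
For $j=1,2$, let $\xi_{j,1},\ldots,\xi_{j,N}$ be an orthonormal basis of $\R^N$ which is a Borel function of $s_j$, and let $\beta_{j,i} := \xi_{j,i} \cdot d\varpi_j(s)$. After refinement, for all $I_1,I_2 \subset \{1,\ldots,N\}$,
\[ \rank \{ \beta_{j,i} : i \in I_j, \ j=1,2 \} \geq c_1 \# I_1 + c_2 \# I_2. \]
\end{proposition}
\begin{proof}
The frames have no regularity, so the first task is to make them tame. Adjoin their entries to $s$ one at a time, keeping an entry only if the enlarged vector is generic. By proposition \ref{generic}(a), each rejected entry is, after refinement, a tame function of the variables already kept, up to $O(\delta^\kappa)$. The result is a generic vector $\sigma$ extending $s$ and tame maps $\Pi_j(\sigma) = (\varpi_j(s), \Xi_{j,1}(\sigma),\ldots,\Xi_{j,N}(\sigma))$ with
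\begin{equation} \Pi_j(\sigma) = (s_j,\xi_{j,1},\ldots,\xi_{j,N}) + O(\delta^\kappa). \label{lift} \end{equation}
The main term on the right is a function of $\pi_j w$. Without changing ranks, replace $\beta_{j,i}$ by the one-form $\Xi_{j,i} \cdot d\varpi_j$ in the variables $\sigma$. Let ${\mathcal A}$ be the countable ring generated by the components of $\Pi_1,\Pi_2$ and all their derivatives. Refine so that its elements have orders, and let $\F$ be the associated field. By proposition \ref{generic}(d), differentiation does not decrease orders, so it descends to $\F$.

Put $u_j := \# I_j$ and write the rank in question as $u_1 + u_2 - \nu$. Suppose, for a contradiction, that
\begin{equation} \nu > (1-c_1) u_1 + (1-c_2) u_2. \label{unstable} \end{equation}
For each $j$ the forms $\beta_{j,i}$, $i \in I_j$, are independent, so their two spans meet in dimension $\nu$. Choose a basis $\theta_1,\ldots,\theta_\nu$ of the intersection with coefficients in ${\mathcal A}$. Enlarge the probability space by an independent uniform variable $\lambda \in Q^\nu$. Proposition \ref{generic}(a) shows that $(\sigma,\lambda)$ is generic. Adjoin $\lambda$ to ${\mathcal A}$, refine again, and consider the closed two-form
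\[ \omega := d ( \lambda_1 \theta_1 + \cdots + \lambda_\nu \theta_\nu ) \]
in the variables $(\sigma,\lambda)$. Let $2m$ be its rank over $\F$, and let $\ell_j$ be the dimension of the image of $\ker d\Pi_j$ in the quotient by $\ker \omega$. Over $\F$ one has, for either $j$ and suitable coefficients $a_{j,i}$,
\[ \omega = \sum_{i \in I_j} \left( d a_{j,i} \wedge \beta_{j,i} + a_{j,i} \, d\Xi_{j,i} \wedge d\varpi_j \right). \]
Thus $\ker d\Pi_j$ is isotropic, and its elements annihilated by the $u_j$ forms $da_{j,i}$ belong to $\ker \omega$. Consequently
\begin{equation} \ell_j \leq m \quad \mbox{and} \quad \ell_j \leq u_j. \label{isotropic} \end{equation}
Moreover, the vectors $\partial/\partial \lambda_l$ are independent modulo $\ker \omega$, since their contractions with $\omega$ are the $\theta_l$.

The next task is to find approximate first integrals for $\ker \omega$. Decrease $\kappa$ so that every minor of positive order of the matrices with rows $(d\Pi_j, \omega)$ has order at least $\kappa$. Given a small $\epsilon>0$, choose a ball $B'$ of radius $\delta^\epsilon$, centered at a value of $(\sigma,\lambda)$, such that
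\[ \Omega' := \Omega \cap \{ (\sigma,\lambda) \in B' \} \]
has probability at least $\delta^{C' \epsilon}$, where $C'$ depends only on the dimension. Take Taylor series at the center. Regard their coefficients as elements of the ${\mathbb Q}$-algebra of sequences bounded by $\delta^{-o(1)}$, modulo those bounded by $\delta^{\kappa - o(1)}$. Minors of order zero become invertible series, and the minors of positive order just mentioned become zero.

Fix an invertible $2m \times 2m$ minor of $\omega$. The kernel of $\omega$ then has a basis of the form $\partial_a + \sum_e f_{ae} \partial_e$, with $e$ ranging over the columns of that minor and $a$ over the other variables. Since $\omega$ is closed, the kernel is involutive, so these fields commute. Their formal flows give $2m$ first integrals $q = (q_1,\ldots,q_{2m})$ whose differentials generate the rows of $\omega$. Normalize $q$ so that at the center it vanishes and $dq$ consists of the rows of the chosen minor. For each $j$, the module generated by $d\Pi_j$ and $dq$ has a basis, with an invertible minor, made up of some components of $d\Pi_j$ and the differentials of $\ell_j$ components $q^{(j)}$ of $q$. Completing these functions to formal coordinates shows that $q$ is a power series $F_j(\Pi_j,q^{(j)})$.

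Choose representatives for the coefficients of $q$ and $F_j$, and truncate at a fixed degree exceeding $\kappa/\epsilon$. Now $q$ and $F_j$ are real polynomials of bounded degree, and Taylor's theorem gives $q = F_j(\Pi_j,q^{(j)}) + O(\delta^{\kappa-o(1)})$ on $B'$. In view of \eqref{lift}, for small $\delta$:
\begin{enumerate}
\item[(i)] on $\Omega'$, the point $q(\sigma,\lambda)$ is within $\delta^{\kappa/2}$ of a set $\Gamma_j(\pi_j w) \subset \R^{2m}$ which depends only on $\pi_j w$ and is a polynomial image of $\R^{\ell_j}$ of bounded degree;
\item[(ii)] on $B'$, some $2m \times 2m$ minor of $dq$ and some $\nu \times \nu$ minor of $\partial_\lambda q$ are at least $\delta^{o(1)}$ in absolute value.
\end{enumerate}

It remains to contradict \eqref{hyper}. Let $D := \lfloor \delta^{-\eta} \rfloor$. Given a probability density on $\R^{2m}$, there is a nonzero polynomial of degree at most $D$ such that each component of the complement of its zero set has mass $O(D^{-2m})$; see \cite{gk2015} and \cite{guth2016}. Apply this to the law of $q(\sigma,\lambda)$ on $\Omega'$, averaged over balls of radius $\delta^{\kappa/2}$. Multiply the polynomial by $O(D)$ linear factors which cut $Q^{2m}$ into cubes of side $1/D$. Let $O_i$ be the resulting components in $Q^{2m}$.

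Discard the points of $B'$ which $q$ sends within $\delta^{\kappa/2}$ of the zero set. They form a set of complexity $O(D^{O(1)})$, with exponent independent of $\epsilon$. By (S2), (ii), and B\'ezout's theorem, its measure is at most $\delta^{\kappa/2-\eta-o(1)}$. Fix $\eta$ so small that proposition \ref{generic}(b) applies. The discarded probability is then at most a fixed positive power of $\delta$, which is negligible compared with $\delta^{C'\epsilon}$ if $\epsilon$ is small.

Let $P_i$ be the probability of the remaining part of $\Omega'$ on which $q \in O_i$, so that $P_i \lesssim D^{-2m}$. Let $e_{j,i}$ be the proportion of points $y \in E_j$ for which $\Gamma_j(y)$ is defined and meets $O_i$. A polynomial of degree $O(D)$ divides $\R^{\ell_j}$ into $O(D^{\ell_j})$ components, so $\sum_i e_{j,i} \lesssim D^{\ell_j}$. For fixed $w$, (ii) shows that the values of $\lambda$ contributing to $P_i$ have measure at most $\delta^{-o(1)} D^{-\nu}$. Hence (i) and \eqref{hyper} give
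\[ P_i \leq \delta^{-o(1)} D^{-\nu} e_{1,i}^{c_1} e_{2,i}^{c_2}. \]
Put $c := c_1 + c_2$. Take the geometric mean of the two bounds for $P_i$ with weights $1 - \frac{1}{c}$ and $\frac{1}{c}$, and sum by H\"older's inequality:
\[ \tfrac{1}{2} \delta^{C'\epsilon} \leq \sum_i P_i \leq \delta^{-o(1)} D^{\Delta/c}, \]
where
\[ \Delta := c_1 \ell_1 + c_2 \ell_2 - 2m(c-1) - \nu = \sum_j (2c_j - 1)(\ell_j - m) + \sum_j (1-c_j) \ell_j - \nu. \]
By \eqref{exponents}, \eqref{unstable}, and \eqref{isotropic}, $\Delta$ is negative. This is impossible once $C' \epsilon < \eta |\Delta|/c$.
\end{proof}

\subsection{The proof of theorem \ref{cells}}

\begin{proof}[Proof of theorem \ref{cells}.]
Let $S_j := s_j(\Omega)$. Changing variables by $Z_j$ and $Z$ gives
\begin{equation} |S_j| \leq \delta^{-b_j - o(1)} |E_j|, \qquad |s(\Omega)| = \delta^{-b+o(1)} |W|. \label{volumes} \end{equation}
The sets $S_j$ are now frozen; the second estimate persists under later refinements. By the theorems of Brenier and McCann \cite[chapters 2 and 4]{villani2003}, applied to the transport of $S_j$ to the unit ball, there is a convex $1$-Lipschitz function $\varphi_j$ on $\R^N$ whose Alexandrov Hessian $H_j$ has determinant a constant multiple of $|S_j|^{-1}$ almost everywhere on $S_j$.

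Let $B \supset s(\Omega)$ be a bounded ball on which the first two derivatives of the $\varpi_j$ are at most $\delta^{-o(1)}$. Each $\varphi_j$ is a supremum of affine functions of slope at most one. For a suitable $A \leq \delta^{-o(1)}$, the function
\[ \Phi(s) := A |s|^2 + \varphi_1(\varpi_1(s)) + \varphi_2(\varpi_2(s)) \]
is therefore convex on $B$, and its Hessian is at least $I + \sum_j d\varpi_j^T H_j \, d\varpi_j$ almost everywhere on $s(\Omega)$. The integral of the Hessian determinant of a convex function is at most the measure of its subgradient image, so
\begin{equation} \int_{s(\Omega)} \det \Big( I + \sum_j d\varpi_j^T H_j \, d\varpi_j \Big) ds \leq \delta^{-o(1)}. \label{transport} \end{equation}

Apply proposition \ref{rankprop} to Borel orthonormal eigenbases of the $H_j$, and refine so that the eigenvalues have orders $-y_{j,i}$. By the Cauchy--Binet formula, for any independent family of the $\beta_{j,i}$, the integrand in \eqref{transport} is at least $\delta^{o(1)}$ times the product of the corresponding eigenvalues. In particular no $y_{j,i}$ is $+\infty$. Choose the family greedily, in decreasing order of the positive $y_{j,i}$. The sum of the chosen $y_{j,i}$ is
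\[ \int_0^\infty \rank \{ \beta_{j,i} : y_{j,i} > y \} \, dy \geq \sum_j c_j \sum_i \max \{ y_{j,i}, 0 \}. \]
The integrand is thus at least $\delta^{o(1)} |S_1|^{-c_1} |S_2|^{-c_2}$. Together with \eqref{volumes}, this yields
\[ \rho(E_1,E_2) \leq \delta^{b - c_1 b_1 - c_2 b_2 - o(1)}. \]

Since $\pi_j \circ Z = Z_j \circ \varpi_j$, the $N \times N$ minors of $d(\pi_j \circ Z)$ have order at least $b_j$. Apply proposition \ref{generic}(d) to them and to $Z$. Fix $s_0 \in s(\Omega)$ and a small $\eta > 0$, and let $z(r)$ be the Taylor polynomial of $Z(s_0 + \delta^\eta r)$ of a fixed degree exceeding $n + C/\eta$. Then $z$ maps $Q^n$ into $\frac{3}{2} Q^n$, with $J(z) \geq \delta^{b + n \eta + o(1)}$ and $J(\pi_j \circ z) \leq \delta^{b_j - o(1)}$. Any $\eta < \min\{1,\epsilon\}/n$ completes the proof.
\end{proof}

\section{$L^p$-improving estimates for submanifolds}

Translation invariance enters only now. Let $n := d+N$ and, for a polynomial map $\gamma : \R^d \rightarrow \R^N$, let
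\[ \pi_1(t,x) := x, \qquad \pi_2(t,x) := x + \gamma(t). \]
Let $\mu_\gamma$ be the image under $\gamma$ of Lebesgue measure on $2Q^d$. The symbol $\K(\gamma)$ denotes the best constant in
\begin{equation} \int_F \mu_\gamma * \chi_K \leq \K(\gamma) |K|^{c_1} |F|^{c_2}, \label{K1} \end{equation}
where $K$ ranges over ellipsoids and $F$ over Borel sets. When $c_1 = c_2$, it may instead denote the best constant in
\begin{equation} \mu_\gamma(K) \leq \K(\gamma) |K|^{2c_1 - 1}. \label{K2} \end{equation}
The results below hold with either meaning. In both cases $\K(\gamma)$ is bounded below when the degree and coefficients of $\gamma$ are bounded.

\begin{theorem} \label{straight}
Let $c_1,c_2$ be rational and satisfy \eqref{exponents}. Suppose that $\gamma$ has degree and coefficients bounded by $M$ and that $z : Q^n \rightarrow \frac{3}{2} Q^n$ is a polynomial map of degree at most $M$. For every $\epsilon > 0$,
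\[ J(z)^{1+\epsilon} \leq C \, \K(\gamma) \, J(\pi_1 \circ z)^{c_1} J(\pi_2 \circ z)^{c_2}, \]
where $C$ depends only on $d,N,c_1,c_2,M$, and $\epsilon$.
\end{theorem}

\subsection{Straightening by translation to infinity}

Theorem \ref{straight} will be reduced to families depending on one parameter $\tau \rightarrow 0$. In this subsection, \emph{analytic} means real-analytic jointly in $\tau$ and the other variables near a base point at which $\tau = 0$. The base point may be moved by an arbitrarily small amount whenever convenient. The polynomial $\gamma$ has analytic coefficients depending on $\tau$, and differentials never include $\tau$. Let $\ord f$ be the exponent of the largest power of $\tau$ dividing $f$; this extends to quotients. For a matrix $A$ with $r$ rows, let $v(A)$ be the least order of its $r \times r$ minors. If $A$ has entries in ${\mathcal O} := \R[[\tau]]$, then $v(A)$ is the real codimension in ${\mathcal O}^r$ of the module generated by its columns.

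A \emph{test pair} consists of an analytic $N \times N$ matrix $G(\tau)$ and an analytic map $\phi(r,\tau)$, with $r$ and $\phi$ in $\R^d$, for which the numbers
\[ g := v(G), \qquad b := v(d\phi), \qquad h := v \big( G, \ d(\gamma \circ \phi) \big) \]
are finite. Informally, $\tau^g$ is the volume of a box, $\tau^b$ is the measure of a piece of the submanifold, and $\tau^h$ is the volume of their sum.

\begin{proposition} \label{infinity}
Let $z(w,\tau) = (t,x)$, $w \in \R^n$, be analytic, with $a_0 := v(dz)$ finite, and let $a_j := v(d(\pi_j \circ z))$. There is a test pair such that
\[ g + b \leq a_0 + n, \qquad g \geq a_1, \qquad g + h \geq a_1 + a_2, \]
and the base value of $\phi$ is as close as desired to that of $t$.
\end{proposition}
\begin{proof}
First, an analytic change of coordinates puts $z$ in the triangular form
\begin{equation} z_i = f_i(w_1,\ldots,w_{i-1},\tau) + \tau^{e_i} w_i, \qquad i = 1,\ldots,n. \label{triangular} \end{equation}
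Indeed, suppose this holds for indices less than $i$, with base point $w=0$. Subtracting from $z_i$ its restriction to $w_i = \cdots = w_n = 0$ leaves $\tau^{e_i} f$ with $\ord f = 0$. At $\tau = 0$ and some nearby $w$, one has $\partial f/\partial w_k \neq 0$ for some $k \geq i$, so $f$ (less a constant) can serve as the next coordinate there. Once \eqref{triangular} is achieved, replace $w$ by $\tau w$. Then $\sum e_i = a := a_0 + n$, and each coefficient of a power of $\tau$ in $z$ is a polynomial in $w$. Thus $z$ defines a map from ${\mathcal O}^n$ to itself which is constant modulo $\tau$.

Call the coefficient of $\tau^l$ in $z_i$ \emph{free} if $l \geq e_i$. Solving \eqref{triangular} successively shows that the free coefficients take arbitrary real values, and that each of the remaining $a$ coefficients is a polynomial in finitely many free coefficients of earlier coordinates. Take $L \geq a$ so large that only coefficients with $l < L$ occur in these polynomials, and put $V := {\mathcal O}/\tau^L {\mathcal O}$. The image of $z$ in the real vector space $V^d \times V^N$ is then a polynomial graph of codimension $a$:
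\[ t = t(s), \qquad x = x(s,u), \]
where $s$ and $u$ are the free coefficients of $t$ and $x$. Its tangent space ${\mathcal T}$ at $z(w)$ contains the image of $dz(w) {\mathcal O}^n$, and equals it by comparison of codimensions. It follows that ${\mathcal T}$ is stable under multiplication by $\tau$ and that
\begin{equation} \dim d\pi_j({\mathcal T}) \leq NL - a_j, \label{projections} \end{equation}
where $d\pi_1(\dot t, \dot x) = \dot x$ and $d\pi_2(\dot t, \dot x) = \dot x + d\gamma(t) \dot t$. These properties are polynomial identities in $(s,u)$, so they hold over any extension of $\R$.

Now substitute $u = \lambda u'$ and let $\lambda \rightarrow \infty$. Precisely, regard ${\mathcal T}$ as a vector space over $\R(s,u',\lambda)$. Let $\overline{\mathcal T}$ be the space over $\R(s,u')$ consisting of the limits of those vectors in ${\mathcal T}$ whose components have degree at most zero in $\lambda$. This is the limit in the Grassmannian. Since $d\pi_j$ does not involve $\lambda$, the space $\overline{\mathcal T}$ has codimension $a$, is stable under $\tau$, and satisfies \eqref{projections}. Let ${\mathcal D}$ be its projection to the $t$ component and let ${\mathcal G} := \{ \dot x : (0,\dot x) \in \overline{\mathcal T} \}$. Then
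\[ {\mathcal G} \subset d\pi_1(\overline{\mathcal T}) \cap d\pi_2(\overline{\mathcal T}), \qquad {\mathcal G} + d\gamma({\mathcal D}) \subset d\pi_1(\overline{\mathcal T}) + d\pi_2(\overline{\mathcal T}). \]
If $g$, $b_0$, and $h_0$ are the codimensions of ${\mathcal G}$, ${\mathcal D}$, and ${\mathcal G} + d\gamma({\mathcal D})$, it follows that
\begin{equation} g + b_0 = a, \qquad g \geq a_1, \qquad g + h_0 \geq a_1 + a_2. \label{codim} \end{equation}

The purpose of the limit is that ${\mathcal D}$ is involutive and ${\mathcal G}$ is constant along it. To see this, let $\zeta,\zeta' \in {\mathcal T}$ have finite limits. As a vector field on the graph, $\zeta$ acts by
\[ \partial_\zeta = \zeta_s \cdot \partial_s + \lambda^{-1} \zeta_u \cdot \partial_{u'}, \]
where $\zeta_s$ and $\zeta_u$ are among the components of $\zeta$. The bracket $\partial_\zeta \zeta' - \partial_{\zeta'} \zeta$ belongs to ${\mathcal T}$, and in the limit the derivatives in $u'$ disappear. Thus
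\[ (\zeta_s \cdot \partial_s) \zeta' - (\zeta'_s \cdot \partial_s) \zeta \in \overline{\mathcal T} \quad \mbox{for all } \zeta,\zeta' \in \overline{\mathcal T}. \]
The $t$ component of this relation says that ${\mathcal D}$ is involutive, with $u'$ as a parameter. Taking $\zeta'_s = 0$ shows that derivatives along ${\mathcal D}$ of sections of ${\mathcal G}$ lie in ${\mathcal G}$.

Fix a real $u'$, and work near a real $s$, avoiding the zeros of the finitely many denominators and nonzero minors involved. The Frobenius theorem gives an analytic parametrization $t(r) \in V^d$ of a leaf of ${\mathcal D}$, along which ${\mathcal G}$ is a fixed submodule of $V^N$. Choose a matrix $G$, polynomial in $\tau$, whose columns generate the preimage of ${\mathcal G}$ in ${\mathcal O}^N$; then $v(G) = g$. Regard $t(r)$ as a polynomial in $\tau$ of degree less than $L$, and consider $t(r) + \tau^L r'$ with $r' \in \R^d$. At each real point its partial derivatives generate the preimage of ${\mathcal D}$ in ${\mathcal O}^d$. By Nakayama's lemma, $d$ of them suffice at the base point. Freezing the other variables defines $\phi$, and $v(d\phi) \leq b_0$. At every nearby real point, the columns of $G$ and $d(\gamma \circ \phi)$ lie in a module of codimension at least $h_0$. Hence $h \geq h_0$, and \eqref{codim} finishes the proof.
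\end{proof}

This suffices for \eqref{K1}. To reach \eqref{K2}, the box is replaced by the geometric mean of itself and the tangent box of the sum. Replacing $\tau$ by $\tau^2$ beforehand, which doubles all orders, makes that mean available.

\begin{proposition} \label{mean}
Suppose that $\gamma$ and the test pair $(G,\phi)$ are even in $\tau$. There is a test pair $(G^*,\phi^*)$, with base value as close as desired to that of $\phi$, such that $(G^*)^{-1} d(\gamma \circ \phi^*)$ is analytic and
\[ g^* = h^* = \tfrac{1}{2}(g+h), \qquad g^* + b^* \leq g + b. \]
\end{proposition}
\begin{proof}
Let $y := G^{-1} \gamma \circ \phi$. Put $dy$ in Smith normal form over the discrete valuation ring of quotients of analytic functions with denominators of order zero. Move the base point to an $r_0$ at which the changes of basis are analytic and invertible and $\tau^{-b} \det d\phi \neq 0$. This produces analytic frames $X_1,\ldots,X_d$ of vector fields and $e_1,\ldots,e_N$ of $\R^N$, and positive integers $m_1,\ldots,m_l$, such that
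\[ X_i y = \tau^{-2m_i} e_i \ \ (i \leq l), \qquad X_i y \mbox{ is analytic} \ \ (i > l). \]
Set $m_i := 0$ for $i > l$ and $m := \sum m_i$, so that $h = g - 2m$. Let $Y_i := \tau^{m_i} X_i$, and let ${\mathcal R}$ be the module over the analytic functions generated by the vectors $\tau^{-m_k} e_k$. Clearly $Y_i y \in {\mathcal R}$.

In addition, $Y_i {\mathcal R} \subset {\mathcal R}$. Write $X_i e_j = \sum_k \Gamma_{ij}^k e_k$ with analytic coefficients. The inclusion amounts to
\begin{equation} \ord \Gamma_{ij}^k \geq m_j - m_i - m_k, \label{christoffel} \end{equation}
which is trivial for $j > l$. For $j \leq l$, the $e_k$ component of the identity
\[ \tau^{-2m_j} X_i e_j = X_j (X_i y) + [X_i,X_j] y \]
gives $\ord \Gamma_{ij}^k \geq 2m_j - 2\max\{m_i,m_k\}$. Averaging this with $\ord \Gamma_{ij}^k \geq 0$ proves \eqref{christoffel}.

Every iterated derivative of $y$ along the $Y_i$ therefore lies in ${\mathcal R}$. Define
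\[ \phi^*(r) := \phi \big( \exp(r_1 Y_1) \circ \cdots \circ \exp(r_d Y_d)(r_0) \big), \]
and let $G^*$ have columns $\tau^{-m_k} G e_k(r_0)$. These are analytic, being equal to $Y_k(\gamma \circ \phi)(r_0)$ when $k \leq l$. The nonconstant Taylor coefficients of $\gamma \circ \phi^*$ in $r$ are multiples of iterated derivatives of $Gy$ at $r_0$, so they lie in $G^* {\mathcal O}^N$. Thus $(G^*)^{-1} d(\gamma \circ \phi^*)$ is analytic and $h^* = g^* = g - m$. Finally $\det d\phi^*(0)$ has order $b+m$, so $b^* \leq b+m$.
\end{proof}

\begin{proof}[Proof of theorem \ref{straight}.]
It may be assumed that $\epsilon < 1$ is rational. Let $M' := \lceil 12 d/\epsilon \rceil$. For a polynomial map $\phi : Q^d \rightarrow 2Q^d$ of degree at most $M'$ and an invertible real matrix $G$, define $\Psi(r,x) := \gamma(\phi(r)) + Gx$ on $Q^n$. B\'ezout's theorem and the equivalence of norms on polynomials give $|\phi(Q^d)| \gtrsim J(\phi)$, while $|\Psi(Q^n)| \lesssim J(\Psi)$ by (S3). Apply \eqref{K1} with $F = \Psi(Q^n)$ and with $K$ the smallest ellipsoid containing $G Q^N$. The result is
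\begin{equation} |\det G|^{1-c_1} J(\phi) \leq A \, J(\Psi)^{c_2} \label{test} \end{equation}
for some $A$ with $1 \leq A \lesssim \K(\gamma)$. In the case of \eqref{K2}, consider only those pairs for which all entries of $G^{-1} d(\gamma \circ \phi)$ are at most $1$ in absolute value on $Q^d$. Then $\gamma(\phi(Q^d))$ lies in an ellipsoid of volume $O(|\det G|)$, and \eqref{test} holds again.

The triples $(\gamma,z,A)$, with $\gamma$ and $z$ as in the theorem and $A \geq 1$, for which \eqref{test} holds for all the pairs under consideration form a semialgebraic set. It suffices to show that
\[ \frac{J(z)^{1+\epsilon}}{A \, J(\pi_1 \circ z)^{c_1} J(\pi_2 \circ z)^{c_2}} \]
is bounded on the part of this set where $J(z) > 0$. If not, it tends to infinity along a semialgebraic curve as $\tau \rightarrow 0^+$. By Puiseux's theorem, after reparametrization the coefficients of $\gamma$ and $z$ are analytic in $\tau$ and $A$ is meromorphic. In the notation of proposition \ref{infinity}, with base point $w = 0$,
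\begin{equation} (1+\epsilon) a_0 < \ord A + c_1 a_1 + c_2 a_2. \label{violation} \end{equation}
Since $\ord A \leq 0$ and $a_1,a_2 \leq a_0$, it must be that $a_0 > 0$. Replacing $\tau$ by a high power makes $a_0$ as large as desired.

Apply proposition \ref{infinity}. In the case of \eqref{K2}, replace $\tau$ by $\tau^2$ and apply proposition \ref{mean} as well. Because $c_1 g + c_2 h = (c_1 - c_2) g + c_2 (g+h)$, in either case the resulting test pair satisfies
\[ g + b \leq a_0 + 2n \leq (1 + \tfrac{\epsilon}{4}) a_0, \qquad c_1 g + c_2 h \geq c_1 a_1 + c_2 a_2. \]
Choose a base point $r_0$ where $\tau^{-b} \det d\phi \neq 0$, and an integer $e$ between $\frac{\epsilon a_0}{4d}$ and $\frac{\epsilon a_0}{2d}$. Replace $\phi$ by the Taylor polynomial of degree $M'$ of $\phi(r_0 + \tau^e r)$. The error is $O(\tau^{3a_0})$ in $C^1(Q^d)$, whereas $g$, $h$, and $b + de$ are at most $2a_0$. For small $\tau$, the new $\phi$ therefore maps $Q^d$ into $2Q^d$ and satisfies $J(\phi) \gtrsim \tau^{b+de}$ and $J(\Psi) \lesssim \tau^h$. In the case of \eqref{K2}, $G^{-1} d(\gamma \circ \phi)$ also tends to zero. So \eqref{test} applies, and it gives
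\[ \ord A + c_1 g + c_2 h \leq g + b + de < (1+\epsilon) a_0. \]
This contradicts \eqref{violation}.
\end{proof}

\subsection{The proofs of theorems \ref{main} and \ref{testing}}

Theorems \ref{cells} and \ref{straight} combine into an estimate which is uniform over polynomial maps.
\begin{proposition} \label{uniform}
Let $c_1,c_2$ and $\gamma$ be as in theorem \ref{straight}. Suppose that the image under $\gamma$ of Lebesgue measure on $Q^d$ has density at most $\delta^{-1}$, where $0 < \delta < 1$. Then for every $\epsilon > 0$ and all Borel sets $E_1,E_2$,
\[ \int_{Q^d} \int_{\R^N} \chi_{E_1}(x) \chi_{E_2}(x + \gamma(t)) \, dx \, dt \leq C \delta^{-\epsilon} \K(\gamma) |E_1|^{c_1} |E_2|^{c_2}, \]
where $C$ depends only on $d,N,c_1,c_2,M$, and $\epsilon$.
\end{proposition}
\begin{proof}
Decompose $E_1$ into cubes. By translation invariance and H\"older's inequality, using $c_1 + c_2 \geq 1$, it suffices to bound the supremum $\rho^*$ of $\rho(E_1,E_2)$ over sets $E_1 \subset Q^N$ and $E_2$ in a fixed ball. For these,
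\[ \rho(E_1,E_2) \leq \delta^{-1} |E_1|^{1-c_1} |E_2|^{1-c_2} \lesssim \delta^{-1}. \]
Suppose that $\delta^\epsilon \rho^*/\K(\gamma) \rightarrow \infty$ along a sequence. Then $\delta \rightarrow 0$. Choose sets with $\rho(E_1,E_2) \geq \rho^*/2$. They satisfy \eqref{extremal}, and the last display bounds $|E_1|$ and $|E_2|$, hence also $\Lambda(E_1,E_2)$, below by a fixed power of $\delta$. Apply theorem \ref{cells} and then theorem \ref{straight}, each with a sufficiently small parameter in place of $\epsilon$. Along a subsequence, $\rho^* \lesssim \delta^{-\epsilon/2} \K(\gamma)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of theorems \ref{main} and \ref{testing}.]
One may assume that $\psi$ is smooth and nonnegative and, after shrinking $U$, that $U$ is bounded and $\gamma$ has bounded derivatives. Let $\mu_\psi$ be the convolution kernel of $T$. Let $\zeta_\delta$ be a smooth, nonnegative approximate identity at scale $\delta$ with compact support, and let $T_\delta$ be convolution with $\mu_\psi * \zeta_\delta$.

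For theorem \ref{main}, take rational $c_1 = c_2$ satisfying \eqref{exponents} with $2c_1 - 1 < \alpha$; then $\mu$ satisfies \eqref{K2}. For theorem \ref{testing}, $\mu$ satisfies \eqref{K1} at $(c_1,c_2) = (\frac{1}{p_0}, 1 - \frac{1}{q_0})$, and trivially at $(1,0)$ and $(0,1)$. It therefore does so throughout the triangle with these vertices. Take any rational point of this triangle satisfying \eqref{exponents}.

Cover the support of $\psi$ by $O(\delta^{-d\epsilon})$ cubes $t_0 + \delta^\epsilon Q^d$. On $2Q^d$, the map $t \mapsto \gamma(t_0 + \delta^\epsilon t)$ is within $O(\delta)$ of its Taylor polynomial $\gamma_0$ of degree $\lceil 1/\epsilon \rceil$. Define a polynomial in $d+N$ variables by
\[ \tilde \gamma(t,y) := \gamma_0(t) + C_0 \delta y, \]
with $C_0$ large. The image under $\tilde \gamma$ of Lebesgue measure on $Q^{d+N}$ has density $O(\delta^{-N})$, and a constant multiple of it dominates the corresponding piece of $\mu_\psi * \zeta_\delta$. In the other direction, $\mu_{\tilde \gamma}$ is at most $O(\delta^{-d\epsilon})$ times an average of translates of $\mu$, so $\K(\tilde \gamma) \lesssim \delta^{-d\epsilon}$. Apply proposition \ref{uniform} and sum over the cubes. Since $\epsilon$ is arbitrary, $T_\delta$ is of restricted weak type at $(\frac{1}{p},\frac{1}{q}) = (c_1,1-c_2)$ with constant $O(\delta^{-\epsilon})$ for every $\epsilon > 0$.

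Each pair of exponents with $p<q$ asserted in either theorem is a limit of such rational points. Interpolation with the trivial bound $O(\delta^{-N})$, valid for all $p \leq q$, therefore gives
\begin{equation} \| T_\delta \|_{L^p \rightarrow L^q} \leq C_\epsilon \delta^{-\epsilon} \quad \mbox{for every } \epsilon > 0 \label{epsloss} \end{equation}
on the whole open segment in question.

Finally, either hypothesis implies \eqref{oberlin} for some positive exponent. Applying it to thin slabs shows that no function $\xi \cdot \gamma$ with $|\xi| = 1$ is constant to infinite order at a point of $U$. By compactness and van der Corput's lemma \cite[chapter VIII]{stein1993}, $|\widehat{\mu_\psi}(\xi)| \lesssim |\xi|^{-\kappa}$ for some $\kappa \in (0,1)$. Hence $\|T_{\delta} - T_{2\delta}\|_{L^2 \rightarrow L^2} \lesssim \delta^\kappa$. Interpolating with \eqref{epsloss} at a point slightly farther from $(\frac{1}{2},\frac{1}{2})$ bounds $\|T_\delta - T_{2\delta}\|_{L^p \rightarrow L^q}$ by a positive power of $\delta$. Summation over dyadic $\delta$ proves both theorems.
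\end{proof}

\end{document}
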